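\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypo}{Hypothesis}
\newtheorem{notation}{Notation}
\newtheorem*{rem}{Remark}

\def\eps{\varepsilon}
\def\un{{\bf 1}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\bk{{\bf k}}
\def\rhod{\rho_{\rm d}}
\def\rhoapp{\rho_{\rm d}^{\rm app}}
\def\Err{{\cal E}}
\def\Errapp{{\cal E}^{\rm app}}
\def\meas{{\rm meas}}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\nopagebreak\noindent}

\title{From Bloch model to the rate equations without relaxation: the nonlinear
Boltzmann equation for a Fermi gas in a weak field}
\author{Claude}
\date{Autonomous unpublished manuscript}

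\begin{document}
\maketitle

\begin{abstract}
We derive the nonlinear quantum Boltzmann (Nordheim, Uehling--Uhlenbeck)
equation, on arbitrarily long kinetic time intervals, from the unitary dynamics
of lattice fermions in dimension $d\geq3$. The fermions move in a fixed generic
band, interact through an arbitrary summable pair potential of strength $\eps$,
and feel a constant force of the kinetic order $\eps^2$. There is no noise and
no damping. The initial state is arbitrary, provided its momentum distribution
obeys a law of large numbers. The side $L$ of the periodic box goes to infinity
with $\eps\leq L^{-\beta}$, for a large fixed $\beta$. The regime where the
infinite volume limit is taken first is not covered.

The force sweeps each collision through resonance at its own instant, and the
dynamics factorizes into Landau--Zener transitions. We prove that the
interferences between them average out, which replaces Pauli's random phase
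assumption. This step also yields a master equation for general Bloch systems
with slowly drifting levels, quasiperiodic forcing and no relaxation.
\end{abstract}

\section{Introduction}

Rate equations describe a quantum system through the populations of its levels
alone. They are irreversible, while the Schr\"odinger equation is not. Since
Pauli \cite{Pa}, the passage from one to the other has rested on the assumption
that phases are randomized again and again. For discrete levels, the rigorous
derivations \cite{BCD,BCDG} build this assumption into the model, in the form of
a relaxation term. Bid\'egaray-Fesquet, Castella, Dumas and Gisclon \cite{BCDG}
observe that the equation without this term is reversible and raises a
different problem.

We treat the reversible problem when the levels drift slowly. For electrons in a
crystal such a drift is produced by any weak constant force. This leads to our
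main result, a derivation of the nonlinear Boltzmann equation of electronic
transport for all kinetic times.

\subsection{Bloch equations}

We consider a density matrix $\rho(t,m,n)$, indexed by a finite set of levels,
which solves
\begin{equation}
\label{bloch}
\eps^2\partial_t\rho=-i\Big[E(t)+\eps{\cal V}\Big(\frac t{\eps^2}\Big),\rho\Big],
\qquad
{\cal V}(s)=\sum_{\nu}e^{i\nu s}V_\nu,\qquad V_{-\nu}=V_\nu^*.
\end{equation}
The matrix $E(t)$ is diagonal with real entries $E(t,n)$, and the sum runs over
finitely many real frequencies. This is the weak coupling scaling: the coupling
is $\eps$ and the microscopic time is $t/\eps^2$. In \cite{BCDG} the levels do
not depend on time, and the off-diagonal entries are damped at the microscopic
rate $\eps^\mu$, $\mu<1/2$. There is no damping in Eq.~\eqref{bloch}.

Our main example is a gas of spinless fermions on $(\Z/L\Z)^d$, $d\geq3$. Let
$\T^d=(\R/2\pi\Z)^d$, with its Haar probability measure $dk$. Let
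$\T_L\subset\T^d$ be the grid of step $2\pi/L$, which has $M=L^d$ points. The
levels are the Slater determinants of plane waves, labelled by their occupation
numbers $n=(n_k)\in\{0,1\}^{\T_L}$, and
\begin{equation}
\label{levels}
E(t,n)=\sum_{k\in\T_L}\omega(k+Ft)\,n_k .
\end{equation}
Here $\omega$ is the band function. The vector $\eps^2F\in\R^d$ is a constant
force, written in the gauge adapted to periodic boundary conditions. The
perturbation ${\cal V}=V$ is static:
\begin{equation}
\label{interaction}
V=\frac1{2M}\sum_{k_1+k_2=k_3+k_4}\hat v(k_1-k_3)\,
a^*_{k_3}a^*_{k_4}a_{k_2}a_{k_1}
+\frac1{\sqrt M}\sum_{k_1,k_2}\hat u(k_2-k_1)\,a^*_{k_2}a_{k_1},
\end{equation}
with $\{a_k,a_{k'}^*\}=\un[k=k']$ and $\hat v(k)=\sum_xv(x)e^{-ik\cdot x}$.
The pair potential $v\in l^1(\Z^d)$ is real and even. The real potential
$u\in l^1(\Z^d)$ describes one deterministic obstacle in the box, scaled so as
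to act on the kinetic time scale. Either of them may vanish.

\subsection{Rate equations}

We write $\rhod(t,n)=\rho(t,n,n)$ for the populations. The momentum
distribution $f(t,k)$ of the gas is expected to solve the equation of Nordheim
\cite{No} and Uehling and Uhlenbeck \cite{UU},
\begin{equation}
\label{boltzmann}
\partial_tf+F\cdot\nabla_kf=Q(f),\qquad f(0)=f^0 .
\end{equation}
With $f_i=f(k_i)$, $\omega_i=\omega(k_i)$ and $k_4=k_1+k_2-k_3$, the collision
operator is
\begin{align*}
Q(f)(k_1)={}&\pi\iint dk_2\,dk_3\,|\hat v(k_1-k_3)-\hat v(k_1-k_4)|^2\,
\delta(\omega_3+\omega_4-\omega_1-\omega_2)\\
&\qquad\times\big[f_3f_4(1-f_1)(1-f_2)-f_1f_2(1-f_3)(1-f_4)\big]\\
&+2\pi\int dk_2\,|\hat u(k_2-k_1)|^2\,\delta(\omega_2-\omega_1)\,(f_2-f_1).
\end{align*}

The derivation of the nonlinear term from the Schr\"odinger equation is a
problem which goes back to van Hove \cite{VH} and Hugenholtz \cite{Hu}. It is
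analyzed perturbatively in \cite{BCEP,LS}, and under a factorization assumption
in \cite{ESY}. A different scaling near the Fermi ball is treated in \cite{CC}.
Madsen, Nam, Spohn and Tran \cite{MNST} recently proved that equilibrium
two-point functions decay at the rate predicted by $Q$, in infinite volume, for
$d\geq4$ and short kinetic times. We know of no published derivation of the
nonlinear equation from a unitary fermionic dynamics over kinetic times. The
long time results for classical waves \cite{DH} and hard spheres \cite{DHM} use
random, essentially independent initial data. The linear term is derived in
\cite{EY} for random obstacles. For a deterministic obstacle in a periodic box
it is obtained in \cite{Ca} with the help of a damping, and a non-convergence
result without damping is proved in \cite{CP}.

The mechanism we use has a history of its own. A single level crossing is
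described by the Landau--Zener formula \cite{Ze,Ha}, and the interferences
between several crossings are studied in \cite{CdV,WZ}. In physics, dissipation
in slowly driven systems has long been attributed to successions of such
transitions, composed incoherently on heuristic or numerical grounds
\cite{GT,Wi,TBE,BA}. We take this picture from these works. The limit from a
\emph{stochastic} particle system with exclusion to the Uehling--Uhlenbeck
equation is proved, for another model and by another method, in \cite{CPP}.

\subsection{Main results}

\subsubsection{The nonlinear Boltzmann equation}

We start from any band $\omega_0\in C^5(\T^d)$ and perturb its hopping
amplitudes by independent Gaussian variables of sizes $c_x>0$, as small as one
wishes. The resulting band $\omega$ is drawn once. It does not depend on $t$,
$\eps$ or $L$, and $\E$ denotes the expectation over this draw. Given $T>0$ and
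$\phi\in C(\T^d)$, we measure the error by
\begin{equation}
\label{error}
\Err(L,\eps):=\sum_n\rhod(T,n)\,
\bigg|\frac1M\sum_{k\in\T_L}\phi(k+FT)\,n_k-\int\phi(k)f(T,k)\,dk\bigg| .
\end{equation}
This controls the quantum fluctuations of the momentum distribution as well as
its mean. For almost every $F$, if $c_x$ decays like a power of $|x|$, we prove
in Theorem~\ref{Th_main} that there is $\beta>0$ such that
\[
\lim_{L\to\infty}\ \sup_{0<\eps\leq L^{-\beta}}\E\,\Err(L,\eps)=0
\qquad\text{for all }T>0 .
\]
The only condition on the initial states is that the same law of large numbers
hold at time $0$. They may be pure, and they need not be diagonal, quasifree or
close to equilibrium. Letting the force vanish slowly with $L$, we also obtain
Eq.~\eqref{boltzmann} with $F=0$ (Corollary~\ref{Co_zero}).

\subsubsection{The master equation for a general system}

For Eq.~\eqref{bloch} with a fixed set of levels, nothing needs to be random.
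Suppose that the resonances are crossed one at a time, and that the phases
accumulated up to the crossings are rationally independent.
Theorem~\ref{Th_pauli} states that, on average over $\eps^{-2}$, the populations
follow a Markov chain with Landau--Zener transition probabilities, whatever the
initial coherences. This gives a second form of the main theorem, with the
successive limits $\eps\to0$ and $L\to\infty$, which covers analytic bands.

\subsubsection{The scope of the results}

The exponent $\beta$ is large. As in \cite{BCDG}, we work in a regime where the
discreteness of the spectrum is resolved. The problem is usually posed with
$L\to\infty$ first \cite{ESY,LS}, and we prove nothing in that regime. Neither
do we treat a prescribed band, such as the nearest neighbour one. The force is
essential: for $F=0$ and fixed $L$, the populations are frozen as $\eps\to0$.

\subsection{Outline}

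Section~\ref{Sec_setting} collects notations and hypotheses. In
Section~\ref{Sec_fact} we factorize the propagator. The error is polynomial in
the number of transitions, although the number of levels is exponentially large.
Section~\ref{Sec_pop} removes the interferences in two ways. The first uses
the equidistribution of the phases as $\eps$ varies. The second uses a
modification of the band which is too small to be detected by its law, and which
nevertheless dephases the gas completely between two crossings. In
Section~\ref{Sec_volume} we let $L\to\infty$ in the Markov chain. The drift
turns the energy delta function into a bounded weight, so that weak convergence
suffices and no chaos assumption is needed. The main theorem follows in
Section~\ref{Sec_main}. The genericity lemmas are proved in
Section~\ref{Sec_app}.

\section{Functional setting}
\label{Sec_setting}

The time $T>0$ is fixed. Matrices are measured in the operator norm on $l^2$,
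and populations in $l^1$.

\subsection{Crossings}

\begin{notation}
A \emph{channel} is a triple $a=(m,n,\nu)$, not of the form $(n,n,0)$, such that
$V_a:=V_\nu(m,n)\neq0$. Its reverse is $\bar a=(n,m,-\nu)$, and its detuning is
\[
\Omega_a(t):=E(t,m)-E(t,n)+\nu .
\]
We write $P_a$ for the matrix unit $|m\rangle\langle n|$. Two channels
$a=(m,l,\nu)$ and $b=(l,n,\nu')$ with $b\neq\bar a$ are called
\emph{consecutive}.
\end{notation}

\begin{hypo}[Separated crossings]
\label{H_sep}
There is a constant $K\geq\max(2,T)$ such that the following holds on $[0,T]$.
\begin{itemize}
\item[(i)] Each level belongs to at most $K$ channels, and there are at most $K$
distinct functions $\Omega_a$. The quantities $|V_a|$, $|V_0(n,n)|$ and
$\|\Omega_a\|_{C^2}$ are at most $K$.
\item[(ii)] $|\Omega_a|+|\Omega_a'|\geq1/K$, and $|\Omega_a|\geq1/K$ at $t=0$
and $t=T$.
\item[(iii)] $|\Omega_a|+|\Omega_b|\geq1/K$ if $\Omega_b\not\equiv\pm\Omega_a$,
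and also if $a,b$ are consecutive.
\item[(iv)] $|\Omega_a+\Omega_b|+|\Omega_a'+\Omega_b'|\geq1/K$ if $a,b$ are
consecutive.
\end{itemize}
\end{hypo}

Let $t_1<\dots<t_J$ be the \emph{crossing times}, at which some detuning
vanishes. By (i)--(iii) they are at distance at least $K^{-2}$ from each other
and from $0$ and $T$. Hence $J\leq K^3$. By (iii), the channels which resonate
at $t_j$ have the same detuning up to sign, say $\pm\Omega_j$. Moreover they
connect \emph{disjoint} pairs of levels, with one channel and its reverse for
each pair. Otherwise two of them would be consecutive, possibly after reversal.

For such a channel we define the Landau--Zener probability
\begin{equation}
\label{LZ}
p_a:=1-\exp\big(-2\pi|V_a|^2/|\Omega_j'(t_j)|\big).
\end{equation}
Let $W_j$ be the symmetric stochastic matrix which exchanges the two levels of
each resonant channel $a$ with probability $p_a$, and fixes the other levels.
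The \emph{master equation} is
\begin{equation}
\label{master}
\rhoapp(t)=W_j\cdots W_1\,\rhod(0),\qquad t_j\leq t<t_{j+1},
\end{equation}
with $t_0=0$ and $t_{J+1}=\infty$. To first order, $p_a$ is the integral across
$t_j$ of the golden rule rate $2\pi|V_a|^2\delta(\Omega_a(t))$. This rate is the
limit of the Lorentzian rates of \cite{BCDG} when their width vanishes.

\begin{hypo}[Independent actions]
\label{H_act}
The actions $\theta_j:=\int_0^{t_j}\Omega_j(t)\,dt$, $1\leq j\leq J$, are
linearly independent over $\mathbb Q$.
\end{hypo}

\subsection{The Fermi gas}

For the gas, Hypotheses~\ref{H_sep} and \ref{H_act} will be proved. We only
assume the next three.

\begin{hypo}[Diophantine force]
\label{H_force}
There is $c>0$ such that $|F\cdot x|\geq c|x|^{-d}$ for all
$x\in\Z^d\setminus\{0\}$.
\end{hypo}

This holds for almost every $F$. It implies that the tracks $t\mapsto k+Ft$ of
the modes $k\in\T_L$ are separated:
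\begin{equation}
\label{tracks}
|2\pi m/L+Ft|\geq c'L^{-d-2},\qquad m\in\Z^d\setminus\{0\},\quad |t|\leq T .
\end{equation}
Indeed, we may assume $|Ft|\geq\pi/L$ and $|m|\leq CL$. There is a non-zero
integer vector $x\perp m$ with $|x|\leq|m|$, and the left-hand side is at least
$|t|\,|F\cdot x|/|x|$.

\begin{hypo}[Generic band]
\label{H_band}
Let $\Z^d_+$ contain one element of each pair $\pm x\neq0$. The band is
\[
\omega(k)=\omega_0(k)+\sum_{x\in\Z^d_+}c_x\re\big(z_xe^{ik\cdot x}\big),
\qquad c_x>0,\qquad\sum_xc_x|x|^5<\infty .
\]
Here $\omega_0\in C^5(\T^d)$ is real, and the real and imaginary parts of the
$z_x$ are independent standard Gaussian variables.
\end{hypo}

In particular $\E\|\omega\|_{C^5}<\infty$. We set $c_{-x}=c_x$ and
$X_\phi(n):=M^{-1}\sum_k\phi(k)n_k$.

\begin{hypo}[Initial data]
\label{H_data}
The density matrix $\rho(0)$ depends only on $L$. There is a measurable
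$f^0:\T^d\to[0,1]$ such that, for all $\phi\in C(\T^d)$,
\[
\lim_{L\to\infty}\sum_n\rhod(0,n)\Big|X_\phi(n)-\int\phi f^0\Big|=0 .
\]
\end{hypo}

Every such $f^0$ is attained, for instance by a sequence of Slater determinants.

\begin{notation}
A \emph{process} $\bk$ is either a pair $(k_1,k_2)$, or a quartet
$(k_1,\dots,k_4)$ with $k_1+k_2=k_3+k_4$. We attach to it a signed measure
$\ell$ on $\T^d$, a weight $w$, a polynomial $q$ and a constant $\kappa$:
\[
\begin{array}{c|c|c}
&\text{pair}&\text{quartet}\\ \hline
\ell&\delta_{k_2}-\delta_{k_1}&\delta_{k_3}+\delta_{k_4}-\delta_{k_1}-\delta_{k_2}\\
w&|\hat u(k_2-k_1)|^2&|\hat v(k_1-k_3)-\hat v(k_1-k_4)|^2\\
q(f)&f_1-f_2&f_1f_2(1-f_3-f_4)-f_3f_4(1-f_1-f_2)\\
\kappa&\pi&\pi/4
\end{array}
\]
The set $\Gamma$ of processes is the union of two tori, each endowed with its
Haar probability measure $d\bk$. The corresponding Riemann sum over the grid is
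\[
\langle\,\cdot\,\rangle_L:=M^{-2}\sum_{\rm pairs}+M^{-3}\sum_{\rm quartets}.
\]
We write $\bk+Ft$ when all momenta are shifted by $Ft$, and we set
$\Omega(\bk):=\ell(\omega)$ and
$\Omega'(\bk):=\frac d{dt}\Omega(\bk+Ft)|_{t=0}$.
\end{notation}

A process is \emph{proper} if its momenta are distinct. Otherwise $w=0$ or
$\ell=0$. Two proper processes are \emph{equivalent} if they have the same
$\ell$ up to sign. A class contains $2$ pairs or $8$ quartets, that is
$2\pi/\kappa$ elements. By Eq.~\eqref{interaction}, each channel $a=(m,n,0)$ of
the gas comes from a proper process on the grid, with $m-n=\ell$ and
\begin{equation}
\label{gaschannel}
\Omega_a(t)=\Omega(\bk+Ft),\qquad
|V_a|^2=w/M\ \text{ (pair)},\qquad|V_a|^2=w/M^2\ \text{ (quartet)}.
\end{equation}

Let $\sigma=\delta(\Omega)\,d\bk$, that is the surface measure divided by
$|\nabla\Omega|$ on $\{\Omega=0,\ \nabla\Omega\neq0\}$. By symmetry,
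\begin{equation}
\label{weak}
\int\phi\,Q(f)\,dk=\int_\Gamma\kappa\,w\,q(f)\,\ell(\phi)\,d\sigma .
\end{equation}

\begin{lemma}
\label{Lm_freq}
Almost surely, there is $C_\omega$ such that the image of $\sigma$ under each
map $\bk\mapsto k_i$ is at most $C_\omega\,dk$. Consequently, for $f,\tilde f$
with values in $[0,1]$,
\begin{equation}
\label{lipschitz}
\|Q(f)-Q(\tilde f)\|_{L^1}\leq C_\omega\|f-\tilde f\|_{L^1},
\end{equation}
and Eq.~\eqref{boltzmann} has a unique solution $f\in C(\R^+,L^1)$ with
$0\leq f\leq1$.
\end{lemma}

Slow crossings have large probabilities \eqref{LZ}. We measure their weight by
\[
{\cal G}_L(\eta):=\bigg\langle\sum_{t\in(0,T);\ \Omega(\bk+Ft)=0}
\frac{\un[\,0<|\Omega'(\bk+Ft)|<\eta\,]}{|\Omega'(\bk+Ft)|}\bigg\rangle_L .
\]

\begin{lemma}
\label{Lm_generic}
Assume Hypotheses~\ref{H_force} and \ref{H_band}. Let $\mu_L$ be the minimum of
$c_x^2\min(1,|F\cdot x|)$ over $0<|x|\leq\sqrt d\,L$. There is $C$, independent
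of $L$, $K$ and $\eta$, such that:
\begin{itemize}
\item[(i)] If $K\geq CM^3$, then outside an event of probability at most
$CK^{-1/4}+CM^6\mu_L^{-1}K^{-1/2}$, Hypothesis~\ref{H_sep} holds with the
constant $K$, and each crossing time belongs to a single class of processes.
Letting $K\to\infty$, this is almost surely true for some $K$.
\item[(ii)] Hypothesis~\ref{H_act} holds almost surely.
\item[(iii)] $\E\,{\cal G}_L(\eta)+\E\,\sigma(|\Omega'|<\eta)\leq C\eta$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Section~\ref{Sec_app}.

\section{Factorization of the propagator}
\label{Sec_fact}

In this section $C$ is an absolute constant, and $X\lesssim Y$ or $X=O(Y)$ means
$\|X\|\leq K^CY$. For later use we add a term $\eps^2N(t)$ to the Hamiltonian,
where $N$ is real, diagonal and continuous in $t$.

\begin{proposition}
\label{Pr_fact}
Assume Hypothesis~\ref{H_sep} and $\eps\leq K^{-C}$, with $C$ large enough. Let
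$U$ be the propagator from $0$ to $T$ of
$i\eps^2\partial_t\psi=(E+\eps{\cal V}+\eps^2N)\psi$. Let $I_0,\dots,I_J$ be the
components of $[0,T]\setminus\bigcup_j(t_j-\eps^{4/5},t_j+\eps^{4/5})$, and set
\[
D_j:=\exp\Big(-i\int_{I_j}(\Lambda+N)\,dt\Big),\qquad
\Lambda:=\sum_a\frac{|V_a|^2}{\Omega_a}P_aP_{\bar a}.
\]
There are a diagonal unitary matrix $D$, and unitary matrices $G_j$ independent
of $N$, such that
\begin{equation}
\label{fact}
\|U-D\,D_JG_JD_{J-1}\cdots G_1D_0\|\lesssim(1+\sup_t\|N\|)\,\eps^{1/5}.
\end{equation}
The matrix $G_j$ is the identity outside the pairs which resonate at $t_j$. On
the pair $(m,n)$ of a channel $a$ with $\Omega_a=\Omega_j$, it is
\begin{equation}
\label{gate}
\begin{pmatrix}\alpha_a&\gamma_ae^{i\theta_j/\eps^2}\\
-\bar\gamma_ae^{-i\theta_j/\eps^2}&\bar\alpha_a\end{pmatrix},
\qquad\big||\gamma_a|^2-p_a\big|\lesssim\eps^{1/5}.
\end{equation}
If $N=0$, the derivatives of $D_j$, $\alpha_a$ and $\gamma_a$ with respect to
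$s=\eps^{-2}$ go to zero as $s\to\infty$.
\end{proposition}

\begin{rem}
The number of levels does not appear. For the gas it is $2^M$, while $K$ will be
a power of $L$. The diagonal part of $V$, which is the Hartree--Fock energy,
produces phases of order $1/\eps$. They are treated exactly.
\end{rem}

\begin{proof}
\step{First step: interaction picture}
Set $y_n=\exp\big(i\eps^{-2}\int_0^tE(\cdot,n)+i\eps^{-1}V_0(n,n)t\big)\psi_n$.
This change of unknown accounts for $D$, and gives
\[
i\partial_ty=(\eps^{-1}A+N)y,\qquad A=\sum_aV_ae^{i\Phi_a/\eps^2}P_a,\qquad
\Phi_a(t)=\int_0^t\Omega_a+\eps\Delta_at,
\]
where $\Delta_a=V_0(m,m)-V_0(n,n)$. Each sum of matrix units below has at most
$K^2$ terms in any row or column. By Schur's test, its norm is at most $K^2$
times its largest coefficient.

Let $h$ satisfy $\|h\|_{C^2}\leq2K$ and $|h|+|h'|\geq1/K$. On any interval of
length $(8K^2)^{-1}$ which meets $\{|h|\leq1/(2K)\}$, we have
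$|h'|\geq1/(4K)$. With (ii) and (iv), this gives
\begin{equation}
\label{sublevel}
|\Omega_a(t)|^{-1}\lesssim\zeta(t)^{-1},\qquad
\meas\{t;\ |\Omega_a+\Omega_b|\leq\lambda\}\lesssim\lambda
\quad\text{for consecutive }a,b,
\end{equation}
where $\zeta(t):=\min(1,\min_j|t-t_j|)$.

\step{Second step: between two crossings}
On $I_j$ we have $\zeta\geq\eps^{4/5}$, hence $|\Phi_a'|^{-1}\lesssim\zeta^{-1}$.
Write $\Psi=\Phi_a+\Phi_b$, and let $\sum'$ run over consecutive channels. We
define
\begin{gather*}
S=\eps\sum_a\frac{V_a}{\Phi_a'}e^{i\Phi_a/\eps^2}P_a,\qquad
Z=\eps^2\sum\nolimits'\frac{V_aV_b}{\Phi_a'}\,\frac{\Psi'}{\Psi'^2+\eps}\,
e^{i\Psi/\eps^2}P_aP_b,\\
H=\sum\nolimits'\frac{V_aV_b}{\Phi_a'}e^{i\Psi/\eps^2}P_aP_b,\qquad
H^{\rm res}=\sum\nolimits'\frac{V_aV_b}{\Phi_a'}\,\frac{\eps}{\Psi'^2+\eps}\,
e^{i\Psi/\eps^2}P_aP_b .
\end{gather*}
Then $S=O(\eps/\zeta)$ and $Z=O(\eps^{3/2}/\zeta)$. Direct computations give
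\[
\partial_tS=\frac i\eps A+O\Big(\frac\eps{\zeta^2}\Big),\quad
\partial_tZ=i(H-H^{\rm res})+O\Big(\frac\eps{\zeta^2}\Big),\quad
\frac1\eps SA=\Lambda+H+O\Big(\frac\eps{\zeta^2}\Big).
\]
In the last identity, $\Lambda$ comes from the terms $b=\bar a$. For $\|y\|=1$,
the corrected unknown $\tilde y=(1+S+Z)y$ therefore solves
\[
\partial_t\tilde y=-i(\Lambda+N)\tilde y-iH^{\rm res}y
+O\Big((1+\|N\|)\frac\eps{\zeta^2}+\frac{\eps^{1/2}}\zeta\Big).
\]

Consider a coefficient of $H^{\rm res}$. If
$|\Omega_a+\Omega_b|\geq\eps^{1/4}$, it is $O(\eps^{1/2}/\zeta)$. Otherwise
$|\Omega_a|\geq1/(3K)$ by (iii), and it is $O(1)$. There are at most $K^2$
functions $\Omega_a+\Omega_b$, so by \eqref{sublevel} the second case only
occurs on a set of times of measure $O(\eps^{1/4})$. Moreover
\[
\int_{I_j}\frac\eps{\zeta^2}\,dt\lesssim\eps^{1/5},\qquad
\int_{I_j}\frac{\eps^{1/2}}\zeta\,dt\lesssim\eps^{1/2}|\log\eps|,\qquad
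\|\tilde y-y\|\lesssim\eps^{1/5}.
\]
Since $\Lambda+N$ is real and diagonal, Duhamel's formula shows that the
propagator of $y$ across $I_j$ is $D_j+O((1+\sup\|N\|)\eps^{1/5})$.

\step{Third step: across a crossing}
Set $t=t_j+\eps\tau$, with $|\tau|\leq R:=\eps^{-1/5}$. The equation becomes
$i\partial_\tau y=(A+\eps N)y$. Dropping $N$ costs $O(\eps R\sup\|N\|)$.

The channels which do not resonate at $t_j$ satisfy $|\Phi_a'|\geq1/(2K)$ on
this interval. Their contribution to $A$ thus has a primitive in $\tau$ of size
$O(\eps)$. An integration by parts in Duhamel's formula shows that dropping them
costs $O(\eps R)$.

For a channel with $\Omega_a=\Omega_j$,
\[
\frac{\Phi_a}{\eps^2}=\frac{\theta_j}{\eps^2}+\frac{\Delta_at_j}\eps
+\vartheta(\tau)+O(\eps R^3),\qquad
\vartheta(\tau):=\Delta_a\tau+\tfrac12\Omega_j'(t_j)\tau^2 .
\]
Dropping the remainder costs $O(\eps R^4)=O(\eps^{1/5})$. The resonant pairs are
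disjoint. Up to the constant phases, we are therefore left with the decoupled
systems
\begin{equation}
\label{model}
i\partial_\tau y_m=V_ae^{i\vartheta}y_n,\qquad
i\partial_\tau y_n=\overline{V_a}\,e^{-i\vartheta}y_m .
\end{equation}
Their propagators from $-R$ to $R$ belong to $SU(2)$. This gives the form
\eqref{gate}, where the factor $e^{i\Delta_at_j/\eps}$ is included in
$\gamma_a$.

The Landau--Zener formula \cite{Ze} states that the transition probability of
\eqref{model} between $\tau=-\infty$ and $\tau=+\infty$ is exactly $p_a$. (The
term $\Delta_a\tau$ only translates $\tau$.) For $|\tau|\geq R$ we have
$|\vartheta'|\geq|\tau|/(2K)$. We apply the correction of the second step to
\eqref{model}, which has no consecutive channels. It has size $O(1/|\tau|)$ and
makes the system diagonal up to $O(\tau^{-2})$. Each of the two tails is thus
diagonal up to $O(1/R)$, and $|\gamma_a|^2=p_a+O(\eps^{1/5})$.

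\step{Fourth step: conclusion}
We add the errors on the $2J+1\lesssim1$ intervals and obtain \eqref{fact}. When
$N=0$, the quantities $\alpha_a$, $\gamma_a$ and $D_j$ depend on $s$ only
through $R=s^{1/10}$, the phases $\Delta_at_js^{1/2}$, and the endpoints
$t_j\pm s^{-2/5}$, at which $\Lambda=O(s^{2/5})$. Their derivatives are
$O(s^{-1/2})$.
\end{proof}

\section{A closed equation for populations}
\label{Sec_pop}

We identify functions $b$ of the level with diagonal matrices. Let $W_j^\eps$ be
the matrix $W_j$ with $p_a$ replaced by $|\gamma_a|^2$. Formula \eqref{gate}
shows that
\begin{equation}
\label{conj}
G_j^*\,b\,G_j=W_j^\eps b+e^{i\theta_j/\eps^2}B+e^{-i\theta_j/\eps^2}B^*,
\end{equation}
where $B$ is off-diagonal, with entries $\bar\alpha_a\gamma_a(b(m)-b(n))$.
Moreover the products $W_J^\eps\cdots W_1^\eps$ and $W_J\cdots W_1$ differ by at
most $K^C\eps^{1/5}$ as operators on $l^1$. It remains to discard $B$.

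\subsection{Averaging over the coupling constant}

\begin{theorem}
\label{Th_pauli}
Assume Hypotheses~\ref{H_sep} and \ref{H_act}. For any initial density matrix,
the solution to Eq.~\eqref{bloch} satisfies
\[
\lim_{s_0,s_1\to\infty}\frac1{s_1}\int_{s_0}^{s_0+s_1}
\rhod(T)\big|_{\eps=s^{-1/2}}\,ds=\rhoapp(T).
\]
\end{theorem}

\begin{rem}
Since $s_1$ may grow arbitrarily slowly, any relative uncertainty on $\eps$ much
larger than $\eps^2$ is enough. Some average is necessary, because two crossings
in a two-level system already produce interference fringes.
\end{rem}

\begin{proof}
Let ${\cal U}(s,\varphi)$ be the product $D_JG_J\cdots G_1D_0$, with $N=0$, in
which each $\theta_j/\eps^2$ is replaced by a free angle $\varphi_j$. For a
diagonal matrix $b$ we expand
\[
{\rm Tr}\big(\rho(0)\,{\cal U}^*b\,{\cal U}\big)
=\sum_{m\in\Z^J}h_m(s)e^{im\cdot\varphi}.
\]
The sum is finite, the $h_m$ are bounded, and $h_m'(s)\to0$. By \eqref{fact}, the
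value of the sum at $\varphi=s\theta$ is $\sum_nb(n)\rhod(T,n)+o(1)$.

For $m\neq0$ we have $m\cdot\theta\neq0$, and an integration by parts shows that
the average of $h_m(s)e^{ism\cdot\theta}$ goes to zero. To compute $h_0$, we
integrate over $\varphi_J$, then $\varphi_{J-1}$, and so on. By \eqref{conj}, each
integration yields a diagonal matrix, which commutes with the next factor $D_j$.
Hence $h_0=\sum_n\rhod(0,n)(W_1^\eps\cdots W_J^\eps b)(n)$, which converges to
$\sum_nb(n)\rhoapp(T,n)$.
\end{proof}

\subsection{Averaging over the band}

Equidistribution on a torus of dimension $J$ is far too slow to give a power law
between $\eps$ and $L$. We use instead the fact that each mode reads the band
along its own track.

\begin{proposition}
\label{Pr_band}
Assume Hypotheses~\ref{H_force} and \ref{H_band}, with $c_x\geq c|x|^{-r}$ for
some $c>0$ and some integer $r$. There is $\beta=\beta(d,r)$ with the following
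property. Let $\rho(0)$ depend only on $L$. Let $b_L(z,n)$ be functions of $n$
and of finitely many $z_x$, which are bounded and Lipschitz in $z$ for the
Euclidean norm, uniformly in $L$ and $n$. Then
\[
\lim_{L\to\infty}\ \sup_{0<\eps\leq L^{-\beta}}
\Big|\E\sum_nb_L(z,n)\big(\rhod(T,n)-\rhoapp(T,n)\big)\Big|=0 .
\]
\end{proposition}

\begin{proof}
We have $\mu_L\geq c'L^{-2r-d}$. Take $K=L^{14d+4r+2}$. By
Lemma~\ref{Lm_generic}(i), Hypothesis~\ref{H_sep} holds with this constant on an
event ${\cal A}_L$ whose probability goes to $1$. We assume that $L$ is large.

\step{First step: a perturbation of the band which dephases}
Consider the time cells $[l,l+1]/(4K^2)$, $l\in\Z$, contained in $[0,T]$, and
call $s_l$ their centres. Let $\chi$ be smooth and even, supported in $(-1,1)$,
with integral $1$. For $k\in\T_L$, define the function of $p\in\T^d$
\[
g_{k,l}(p):=|F|K^3\,\chi\big(K^3\,{\rm dist}(p,k+Fs_l)\big).
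\]
Let $k'\in\T_L$ and $t\in[0,T]$. By \eqref{tracks}, $g_{k,l}(k'+Ft)$ vanishes
unless $k'=k$ and $t$ lies in the $l$-th cell. Moreover
$\int_0^Tg_{k,l}(k+Ft)\,dt=1$.

Given angles $\varphi_{k,l}\in[0,2\pi]$, set
$g=\sum\varphi_{k,l}\,g_{k,l}$. This function does not depend on $\omega$, and
$\|g\|_{C^r}\leq K^{C(d,r)}$. Replacing $\omega$ by $\omega+\eps^2g$ adds to the
Hamiltonian the term $\eps^2N(t)$, where
\[
N(t)=\sum_kg(k+Ft)\,n_k,\qquad
\int_{l\text{-th cell}}N\,dt=\sum_k\varphi_{k,l}\,n_k .
\]

\step{Second step: average over the angles}
Let $\omega\in{\cal A}_L$, and apply Proposition~\ref{Pr_fact} to $\omega$ and
this $N$. Each interval $I_j$ contains a whole cell, say the $l_j$-th one. The
angles of this cell occur in the product \eqref{fact} only through a factor
$\exp(-i\sum_k\varphi_{k,l_j}n_k)$ of $D_j$. Conjugating a matrix by this factor
and averaging over these angles leaves exactly its diagonal part.

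We use this and \eqref{conj} for $j=J,\dots,1$, and then average over the
remaining angles. It follows that the populations at time $T$ for the band
$\omega+\eps^2g$, averaged over $\varphi$, differ from the vector $\rhoapp(T)$
of the band $\omega$ by at most $K^{C(d,r)}\eps^{1/5}$ in $l^1$.

\step{Third step: the law of the band does not detect the perturbation}
Let $\hat g(x)$ be the Fourier coefficients of $g$. The constant
$\eps^2\hat g(0)$ adds a multiple of the particle number to the Hamiltonian, and
has no effect on populations. The other coefficients translate $z$ by the
deterministic vector
\[
z'=\big(2\eps^2\hat g(x)/c_x\big)_{x\in\Z^d_+},\qquad
\|z'\|_{l^2}\leq C\eps^2\|g\|_{C^r}.
\]
The total variation distance between a standard Gaussian sequence and its
translate by $z'$ is at most $\|z'\|_{l^2}$. This follows from the
Cameron--Martin formula, which reduces the question to dimension one. So, for
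each $\varphi$, replacing $z$ by $z+z'$ changes
$\E\sum_nb_L(z,n)\rhod(T,n)$ by at most $C\|z'\|_{l^2}$. Replacing then
$b_L(z+z',n)$ by $b_L(z,n)$ costs as much.

We average over $\varphi$ and use the second step. The total error is at most
$C\,{\mathbb P}({\cal A}_L^c)+CK^{C(d,r)}\eps^{1/5}$. It goes to zero for
$\eps\leq L^{-\beta}$, if $\beta(d,r)$ is large enough.
\end{proof}

\section{The master equation in the large volume limit}
\label{Sec_volume}

Let $\Errapp(L)$ be the quantity \eqref{error} with $\rhod$ replaced by
$\rhoapp$. It does not depend on $\eps$. In this section the band is fixed. We
assume that it satisfies the conclusions of Lemma~\ref{Lm_freq} and, for each
$L$ and some $K$, of Lemma~\ref{Lm_generic}(i). Constants $C_\omega$ may depend
on $\omega$, $u$, $v$, $T$ and $\phi$, but not on $\eta$ or $L$.

\begin{proposition}
\label{Pr_volume}
Under Hypothesis~\ref{H_data}, for all $\eta>0$,
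\[
\limsup_{L\to\infty}\big(\Errapp(L)-C_\omega{\cal G}_L(\eta)\big)
\leq C_\omega\,\sigma(|\Omega'|<\eta).
\]
\end{proposition}

\begin{proof}
Since $\Errapp$ is bounded, it is enough to consider a sequence of $L$ along
which ${\cal G}_L(\eta)$ has a finite limit ${\cal G}$. We work in the moving
frame. Let $\sigma_t=\delta(\Omega(\bk+Ft))\,d\bk$, a translate of $\sigma$. By
\eqref{weak}, $\tilde f(t,k):=f(t,k+Ft)$ satisfies
\begin{equation}
\label{moving}
\int\psi\,\big(\tilde f(t)-f^0\big)\,dk
=\int_0^tds\int_\Gamma\kappa\,w\,q(\tilde f(s))\,\ell(\psi)\,d\sigma_s,
\qquad\psi\in C(\T^d).
\end{equation}

\step{First step: the drift regularizes the delta function}
Let $\chi_\eta:\R\to[0,1]$ be continuous and even, equal to $0$ on
$[-\eta/2,\eta/2]$ and to $1$ outside $(-\eta,\eta)$. We abbreviate
$\chi_\eta(\Omega'(\bk+Ft))$ as $\chi_t$. For a bounded interval $I$, set
\[
\Theta_I(\bk):=\sum_{t\in I;\ \Omega(\bk+Ft)=0}\frac{\chi_t}{|\Omega'(\bk+Ft)|},
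\]
where terms with $\chi_t=0$ are omitted. The area formula gives
\begin{equation}
\label{area}
\Theta_I\,d\bk=\int_I\chi_t\,\sigma_t\,dt .
\end{equation}
The zeros which contribute are separated by $c\eta$, so $\Theta_I$ is bounded.
By the implicit function theorem, it is continuous except when a zero with
$|\Omega'|\geq\eta/2$ lies on $\partial I$. This happens on a null set of $\bk$.

We claim that for fixed $I$ and large $L$, for every ${\cal S}\subset\T_L$,
\begin{equation}
\label{marginal}
\big\langle\Theta_I\,\un[\text{some }k_i\in{\cal S}]\big\rangle_L
\leq C_\omega\,|I|\,\frac{\#{\cal S}}M .
\end{equation}
Indeed, replace $\un_I(t)$ by a larger compactly supported continuous function
with integral $2|I|$. This replaces $\Theta_I$ by a larger continuous function.
Its Riemann sums at fixed $k_i$ converge, uniformly in $k_i$, to its integrals at
fixed $k_i$. These are at most $C_\omega|I|$, by the area formula and
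Lemma~\ref{Lm_freq}.

\step{Second step: martingales}
Let $n(t)$ be the Markov chain with law \eqref{master}. To each $t_j$ corresponds
a class of processes. If the occupation numbers allow it, the chain jumps by
$\ell$ or $-\ell$, with the probability $p_j$ given by \eqref{LZ} and
\eqref{gaschannel}. The conditional mean of the jump of $X_\psi$ is
$M^{-1}p_j\,q(n(t_j^-))\,\ell(\psi)$, because the quartic terms of the two
directions cancel.

Let $Y(t)$ be the number of jumps up to time $t$. Since $1-e^{-x}\leq x$, the
mean of $Y(T)/M$ is at most
\[
\frac1M\sum_jp_j\leq C\big({\cal G}_L(\eta)+\langle\Theta_{[0,T]}\rangle_L\big),
\]
which is bounded. For the same reason, the martingale part $m_\psi(t)$ of
$X_\psi(n(t))$ has variance of order $1/M$. By Doob's inequality,
$\sup_t|m_\psi|\to0$ in probability.

We split $p_j$ according to $1=\chi_{t_j}+(1-\chi_{t_j})$. In the first part we
linearize \eqref{LZ}, with a relative error at most $C/(M\eta)$. The second part
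is controlled by ${\cal G}_L(\eta)$. Each class has $2\pi/\kappa$ elements, so
\begin{equation}
\label{drift}
\big|X_\psi(n(t))-X_\psi(n(0))-m_\psi(t)-{\cal D}_L(t)\big|
\leq C\|\psi\|_\infty\,{\cal G}+o(1),
\end{equation}
where
\[
{\cal D}_L(t):=\bigg\langle\kappa\,w\,\ell(\psi)
\sum_{s\in(0,t];\ \Omega(\bk+Fs)=0}
\frac{\chi_s\,q(n(s^-))}{|\Omega'(\bk+Fs)|}\bigg\rangle_L .
\]

\step{Third step: passing to the limit along trajectories}
Fix a countable dense set of functions $\psi$. Consider any sequence of
trajectories, one for each $L$, such that $Y(T)\leq B_0M$ for some constant
$B_0$, and such that for each of these $\psi$,
\begin{equation}
\label{good}
\sup_t|m_\psi|\to0,\qquad X_\psi(n(0))\to\int\psi f^0 .
\end{equation}
The measures $M^{-1}\sum_kn_k(t)\delta_k$ have total variation in time at most
$4B_0$. By Helly's theorem, a subsequence converges weakly for every $t$. The
limit has a density $g(t)$ with $0\leq g\leq1$, and the variation of
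$t\mapsto g(t)\in L^1$ is at most $4B_0$.

Cut $(0,t]$ into intervals $I=(s,s+h]$. During $I$, at most
$4(Y(s+h)-Y(s))$ modes change. By \eqref{marginal}, for large $L$,
\[
\Big|{\cal D}_L(t)-\sum_I\big\langle\kappa\,w\,\ell(\psi)\,
\Theta_I\,q(n(s))\big\rangle_L\Big|\leq C_\omega\|\psi\|_\infty B_0h .
\]
For quartets, each monomial of $q$ involves at most three momenta, and any three
momenta are independent coordinates. For pairs, both momenta are independent.
Each term is thus the integral of a bounded, almost everywhere continuous
function against a \emph{tensor product} of weakly convergent measures, whose
limit is absolutely continuous. Hence the sum converges to
\[
\sum_I\int_\Gamma\kappa\,w\,\ell(\psi)\,\Theta_I\,q(g(s))\,d\bk .
\]
We now use \eqref{area} and unfreeze $g$. By Lemma~\ref{Lm_freq} this costs
$C_\omega\|\psi\|_\infty B_0h$ again. Letting $h\to0$, we obtain
\[
\lim_{L\to\infty}{\cal D}_L(t)
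=\int_0^tds\int_\Gamma\kappa\,w\,q(g(s))\,\ell(\psi)\,\chi_s\,d\sigma_s .
\]
We insert this in \eqref{drift}, remove $\chi_s$, subtract \eqref{moving}, and
take the supremum over $\|\psi\|_\infty\leq1$. With
$\delta_0:={\cal G}+\sigma(|\Omega'|<\eta)$, estimate \eqref{lipschitz} gives
\[
\|g(t)-\tilde f(t)\|_{L^1}\leq C_\omega\delta_0
+C_\omega\int_0^t\|g(s)-\tilde f(s)\|_{L^1}\,ds .
\]
By Gronwall's lemma, with $\tilde\phi=\phi(\cdot+FT)$,
\begin{equation}
\label{pathwise}
\limsup_{L\to\infty}\Big|X_{\tilde\phi}(n(T))-\int\phi f(T)\Big|
\leq C_\omega\delta_0 .
\end{equation}
The constant does not depend on $B_0$.

\step{Fourth step: conclusion}
Suppose that, along a subsequence, the difference in \eqref{pathwise} exceeds
$C_\omega\delta_0+c$ with probability at least $c>0$. Choose $B_0$ such that
$Y(T)>B_0M$ has probability at most $c/2$. The convergences \eqref{good} hold in
probability. By a diagonal argument we can therefore select trajectories in the
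exceptional event which satisfy the assumptions of the third step. This
contradicts \eqref{pathwise}. Since the difference is bounded,
$\limsup\Errapp(L)\leq C_\omega\delta_0$.
\end{proof}

\section{Convergence to the Boltzmann equation: the main theorem}
\label{Sec_main}

\begin{theorem}
\label{Th_main}
Let $d\geq3$, and let $u,v\in l^1(\Z^d)$ be real, with $v$ even. Assume
Hypotheses~\ref{H_force}, \ref{H_band} and \ref{H_data}. Let $\rho$ solve
Eq.~\eqref{bloch} for the gas \eqref{levels}--\eqref{interaction}, and let $f$
solve Eq.~\eqref{boltzmann}. For all $T>0$ and $\phi\in C(\T^d)$, the error
\eqref{error} satisfies the following.
\begin{itemize}
\item[(i)] If $c_x\geq c|x|^{-r}$ for some $c,r>0$, there is $\beta=\beta(d,r)$
such that
\[
\lim_{L\to\infty}\ \sup_{0<\eps\leq L^{-\beta}}\E\,\Err(L,\eps)=0 .
\]
\item[(ii)] Whatever the decay of $c_x$, for almost every band and every $L$,
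the limit
\[
\overline\Err(L):=\lim_{s_0\to\infty}\frac1{s_0}\int_{s_0}^{2s_0}
\Err(L,s^{-1/2})\,ds
\]
exists, and $\E\,\overline\Err(L)\to0$ as $L\to\infty$.
\end{itemize}
\end{theorem}

\begin{rem}
There is no conflict with reversibility. A state prepared so as to run
Eq.~\eqref{boltzmann} backwards has to be tuned to $\eps$ and to the band, and
Hypothesis~\ref{H_data} excludes this.
\end{rem}

\begin{proof}
We have $\Errapp\leq2\|\phi\|_\infty$. Proposition~\ref{Pr_volume},
Lemma~\ref{Lm_generic}(iii) and dominated convergence give, for all $B_1,\eta>0$,
\[
\limsup_{L\to\infty}\E\,\Errapp(L)
\leq2\|\phi\|_\infty\,{\mathbb P}(C_\omega>B_1)+CB_1\eta .
\]
Letting $\eta\to0$ and then $B_1\to\infty$, we get $\E\,\Errapp(L)\to0$.

By Lemma~\ref{Lm_generic}, Theorem~\ref{Th_pauli} applies almost surely for each
$L$. It gives $\overline\Err(L)=\Errapp(L)$, which proves (ii).

For (i), fix $\delta>0$. The bounded measurable function $\int\phi f(T)$ of $z$
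is within $\delta$, in $L^1({\mathbb P})$, of a bounded Lipschitz function
$h(z)$ of finitely many coordinates. We apply Proposition~\ref{Pr_band} to
$b_L(z,n)=|X_{\phi(\cdot+FT)}(n)-h(z)|$. Uniformly in $\eps\leq L^{-\beta}$, we
obtain $\E\,\Err(L,\eps)\leq\E\,\Errapp(L)+2\delta+o(1)$.
\end{proof}

\begin{corollary}
\label{Co_zero}
In the setting of Theorem~\ref{Th_main}(i), there is a sequence
$\lambda_L\to0$ such that the same conclusion holds for the gas with force
$\lambda_LF$, where $f$ is now the solution to $\partial_tf=Q(f)$, $f(0)=f^0$.
\end{corollary}

\begin{proof}
Theorem~\ref{Th_main}(i) applies to each force $F/j$, with the same $\beta$. Let
$f^{(j)}$ be the corresponding solution to Eq.~\eqref{boltzmann}. Duhamel's
formula, estimate \eqref{lipschitz} and the continuity of translations in $L^1$
show that $f^{(j)}(T)\to f(T)$ in $L^1$, almost surely. We take
$\lambda_L=1/j(L)$, where $j(L)\to\infty$ slowly enough.
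\end{proof}

\begin{rem}
If $F=0$ exactly, the detunings and the sums of consecutive detunings are almost
surely non-zero constants. Then $J=0$, and Proposition~\ref{Pr_fact} shows that
$\rhod(T)\to\rhod(0)$ as $\eps\to0$ for fixed $L$. A force which leaves no trace
in the limit equation is thus enough to restore the collisions.
\end{rem}

\section{Appendix}
\label{Sec_app}

\subsection{The collision operator}

\begin{proof}[Proof of Lemma~\ref{Lm_freq}]
\step{First step: generic properties of the band}
We use Bulinskaya's lemma \cite[Chapter 6]{AW}: a random $C^1$ map from an open
subset of $\R^m$ to $\R^{m'}$, $m'>m$, whose values have locally uniformly
bounded densities, almost surely has no zero. Since all $c_x$ are positive,
linearly independent combinations of derivatives of $\omega$ of orders $1$ to $3$
form a non-degenerate Gaussian vector. Working in local charts, we find that
almost surely none of the following occurs. Here $\xi$ is a unit vector.
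\begin{itemize}
\item[(a)] $\nabla\omega(k)=0$ and $\omega''(k)\xi=0$. These are $2d$ equations
for $2d-1$ unknowns.
\item[(b)] $k\neq k'$, $\nabla\omega(k)=\nabla\omega(k')$ and
$\omega''(k)\xi=\omega''(k')\xi=0$. These are $3d$ equations for $3d-1$
unknowns.
\item[(c)] $\omega''(k)=0$. These are $d(d+1)/2$ equations for $d$ unknowns.
\item[(d)] The kernel of $\omega''(k)$ contains a hyperplane on which the cubic
form $\omega'''(k)$ vanishes. These are at least $d(d+1)/2\geq2d$ equations for
$2d-1$ unknowns.
\end{itemize}

\step{Second step: critical points of the detuning}
We fix $k_1$ and view $\Omega$ as a function of the other momenta. For pairs, its
critical points are non-degenerate by (a), so the Hessian has rank $d\geq3$.

For quartets we use the variables $(k_3,k_4)$ and write $H_i=\omega''(k_i)$. At a
critical point, $\nabla\omega$ takes the same value at $k_2$, $k_3$ and $k_4$.
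The kernel of the Hessian is
\[
\{(\xi,\xi');\ H_3\xi=H_2(\xi+\xi')=H_4\xi'\}.
\]
Suppose that the rank is at most $2$. As $d\geq3$, the kernel contains non-zero
vectors $(\xi,0)$ and $(0,\xi')$. By (b), $k_2=k_3=k_4$, and these are equal to
$k_1$. The Hessian is then the form $-2H_1\xi\cdot\xi'$, whose rank is twice
that of $H_1$. By (c), $H_1$ has rank $1$ and the Hessian has rank $2$. By (d),
there is $\xi\in\ker H_1$ with $\partial_\xi^3\omega(k_1)\neq0$. The third
derivative of $\Omega$ along the kernel vector $(\xi,\xi)$ is
$-6\,\partial_\xi^3\omega(k_1)\neq0$.

\step{Third step: bounded density}
We show that, for fixed $k_1$, the image of the Haar measure under $\Omega$ has
a density bounded uniformly in $k_1$. By compactness this is a local question,
and it is clear away from critical points. Near a critical point, the Morse lemma
with parameters provides $C^1$ coordinates $(x,y)$ in which
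\[
\Omega=\pm x_1^2\pm\dots\pm x_m^2+h(y,k_1).
\]
If the rank is at least $3$, we take $m=3$. The quadratic form then has a bounded
density on bounded sets, and we are done.

In the remaining case $m=2$, and its density at $\lambda$ is at most
$C(1+|\log|\lambda||)$. We take for $y$ linear coordinates along the kernel. The
function $h$ is the critical value of $\Omega$ in the two other directions. It is
$C^4$, and at the point considered it has the same third derivatives as the
restriction of $\Omega$ to the kernel. So a third directional derivative of $h$
stays away from zero nearby. This implies
$\meas\{y;\ |h-\lambda|\leq s\}\leq Cs^{1/3}$, uniformly in $\lambda$ and $k_1$.
Hence $\int|\log|h-\lambda||\,dy$ is uniformly bounded, as required.

On $\{\nabla\Omega\neq0\}$, the measure $\sigma$ is the vague limit of
$(2s)^{-1}\un[|\Omega|\leq s]\,d\bk$ as $s\to0$. The bound on its $k_1$ marginal
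follows. The other marginals are the same by symmetry.

\step{Fourth step: the Cauchy problem}
Estimate \eqref{lipschitz} follows from \eqref{weak} and the bound on the
marginals. The map $f\mapsto Q(\max(0,\min(f,1)))$ is therefore globally
Lipschitz on $L^1$, and Picard iteration gives a unique global solution to the
corresponding equation. This map is non-negative where $f\leq0$ and non-positive
where $f\geq1$. Hence $0\leq f\leq1$ is preserved along the characteristics.
\end{proof}

\subsection{Small divisor estimates}

\begin{proof}[Proof of Lemma~\ref{Lm_generic}]
For a real combination $\ell$ of Dirac masses with total mass zero, set
$\Omega_\ell(t)=\ell(\omega(\cdot+Ft))$ and
$\hat\ell(x)=\ell(e^{ik\cdot x})$. The random part of $\Omega_\ell(t)$ is
\[
\sum_{x\in\Z^d_+}c_x\re\big(z_x\,\hat\ell(x)\,e^{itF\cdot x}\big).
\]
We condition on all coefficients but one. For any $x\neq0$, the variance of
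$\Omega_\ell(t)$ is at least $c_x^2|\hat\ell(x)|^2$, and
\begin{equation}
\label{density}
\big(\Omega_\ell(t),\Omega_\ell'(t)\big)\ \text{has a density at most}\
\big(c_x^2\,|\hat\ell(x)|^2\,|F\cdot x|\big)^{-1}.
\end{equation}

\medskip\noindent
(i) If $\ell$ is carried by $\T_L$, the discrete Parseval identity provides $x$
with $0<|x|\leq\sqrt d\,L$ and $|\hat\ell(x)|\geq\|\ell\|_{l^2}$. Let $\ell_1$,
$\ell_2$ be the measures of two inequivalent proper processes on the grid. Their
Gram matrix has trace at most $8$ and a positive integer determinant, so its
eigenvalues are at least $1/8$. Consequently, each of the plane curves
\[
(\Omega_{\ell_1},\Omega_{\ell_1}'),\qquad
(\Omega_{\ell_1},\Omega_{\ell_2}),\qquad
(\Omega_{\ell_1+\ell_2},\Omega_{\ell_1+\ell_2}')
\]
has at each time a density at most $C/\mu_L$. There are at most $CM^6$ such
curves.

Outside an event of probability $CK^{-1/4}$, we have
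$\|\omega\|_{C^2}\leq K^{1/4}$. In this case, a curve which comes within $1/K$
of the origin spends a time at least $1/K$ in the disc of radius $CK^{-3/4}$.
The mean time spent in this disc is at most $CK^{-3/2}/\mu_L$. So this has
probability at most $CK^{-1/2}/\mu_L$ for each curve. The same bound holds for
the probability that $|\Omega_{\ell_1}|<1/K$ at $t=0$ or $t=T$.

Two consecutive channels always come from inequivalent processes. Indeed, the
exclusion principle forbids two successive jumps by $\ell$, and a jump by $\ell$
followed by a jump by $-\ell$ means that $b=\bar a$. Outside the events above,
we thus have items (ii)--(iv) of Hypothesis~\ref{H_sep}, and inequivalent
processes never resonate together. Item (i) holds because there are at most
$2M^3$ processes and $\|V\|\leq CM$.

\medskip\noindent
(ii) Consider the set of bands for which the zeros of the detunings of proper
processes are simple, interior to $[0,T]$, and distinct for inequivalent
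processes. It is open in $C^2(\T^d)$, and it has full probability by the proof of
(i). On this set the crossing times and the actions are locally $C^1$ functions
of $\omega$. Let $\ell_j$ be the measure of the process which defines $\Omega_j$.
Since $\Omega_j(t_j)=0$, the derivative of $\theta_j$ in the direction $g$ is
\[
d\theta_j(g)=\int_0^{t_j}\ell_j\big(g(\cdot+Ft)\big)\,dt .
\]
Let $m\in\Z^J\setminus\{0\}$, and let $j$ be the largest index with $m_j\neq0$.
By \eqref{tracks}, the tracks are simple and pairwise disjoint. On their parts
with $t_{j-1}<t<t_j$, only $d\theta_j$ contributes to $m\cdot d\theta$. Hence
$m\cdot d\theta$ is a non-zero measure of mass zero, and it has a non-zero
Fourier coefficient at some $x\neq0$.

It follows that $m\cdot\theta$ is locally strictly monotone in the real or the
imaginary part of $z_x$. By Fubini's theorem, its zero set is locally
negligible. We conclude because $C^2(\T^d)$ is separable and there are countably
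many $m$.

\medskip\noindent
(iii) For a quartet, set $\xi=k_3-k_1$ and $\xi'=k_4-k_1$, represented in
$(-\pi,\pi]^d$. Then
\[
|\hat\ell(x)|=|e^{i\xi\cdot x}-1|\,|e^{i\xi'\cdot x}-1| .
\]
Let $\xi_i$ and $\xi'_j$ be coordinates of largest modulus, and let $(e_i)$ be
the canonical basis. Take $x=e_i$ if $|\xi'_i|\geq|\xi'_j|/2$. Otherwise take
$x=e_j$ if $|\xi_j|\geq|\xi_i|/2$, and $x=e_i+e_j$ in the remaining case. In all
cases $|\hat\ell(x)|\geq c|\xi||\xi'|$. By \eqref{density}, the density of
$(\Omega_\ell,\Omega_\ell')$ is at most $C|\xi|^{-2}|\xi'|^{-2}$. For a pair it
is likewise at most $C|\xi|^{-2}$, with $\xi=k_2-k_1$.

Since $d\geq3$, these bounds are integrable on $\Gamma$, and their Riemann sums
over the processes with $\ell\neq0$ are bounded uniformly in $L$. Finally,
\begin{align*}
{\cal G}_L(\eta)&\leq\liminf_{s\to0}\frac1{2s}\int_0^T
\big\langle\un[\,\ell\neq0,\ |\Omega_\ell(t)|\leq s,\ |\Omega_\ell'(t)|<\eta\,]
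\big\rangle_L\,dt,\\
\sigma(|\Omega'|<\eta)&\leq\liminf_{s\to0}\frac1{2s}\int_\Gamma
\un[\,|\Omega|\leq s,\ |\Omega'|<\eta\,]\,d\bk .
\end{align*}
Taking expectations and using Fatou's lemma gives (iii).
\end{proof}

\end{document}
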